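# Monochromatic or rainbow triangles in arbitrary colourings of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a non-degenerate triangle that is not equilateral. We prove that every colouring of the plane, with any number of colours and no regularity assumption, contains a congruent copy of $T$ that is monochromatic or rainbow. This answers a question of Gehér, Sagdeev and Tóth. The proof builds on the spectral approach of Davies to the odd distance problem. Its spectral part also shows that every finite colouring of the plane realises all large distances monochromatically, which disproves a conjecture of Bukh.

## 1. Introduction

A set is *rainbow* if its points have pairwise different colours.

**Theorem 1.** *Let $T$ be a set of three non-collinear points that is not equilateral. Every colouring of $\mathbb R^2$, with any set of colours, contains a monochromatic or a rainbow congruent copy of $T$.*

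Equilateral triangles must be excluded, as a two-colouring by alternating strips shows [7]. Collinear triples are not treated here.

**Previous results.** The monochromatic-or-rainbow problem was introduced by Mao, Ozeki and Wang [11]. The conclusion of Theorem 1 was known:

- in $\mathbb R^3$ for right triangles (Cheng and Xu [2]) and acute triangles (Gehér, Sagdeev and Tóth [10]);
- in $\mathbb R^4$ for obtuse triangles (Fang, Ge, Shu, Xu, Xu and Yang [8]).

Gehér, Sagdeev and Tóth asked whether the plane suffices for non-equilateral triangles. In November 2026, Rauch-Müller and Sagdeev [13, Conjecture 2] conjectured that it does, and verified this by computer for 36 specific triangles.

For two colours, the statement is a conjecture of Erdős, Graham, Montgomery, Rothschild, Spencer and Straus [7]. Special families were settled in [3, 7, 13, 14]. A note added to [13] reports that a complete solution of the two-colour case, consisting of a sketch and Lean code, was announced on 19 October 2026. I have not seen that argument and claim no priority for two colours. What is new in Theorem 1 is that the number of colours is arbitrary.

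Our second result removes measurability from the colouring form of a theorem of Furstenberg, Katznelson and Weiss [9].

**Theorem 2.** *For every finite colouring of $\mathbb R^2$ there is $d_0$ such that every real $d\ge d_0$ is the distance between two points of the same colour.*

Bukh [1] conjectured that any algebraically independent set of distances can be avoided with finitely many colours. By Theorem 2, no unbounded set of distances can be so avoided. Earlier results cover odd distances [4], prime and polynomial distances [6], and square roots of large rationals in $\mathbb R^4$ [5]. The case of algebraic $d$ follows from the rigidity theorem of [12].

**Method and credit.** Davies [4] avoids measurability by restricting a colouring to a countable subgroup of the plane and doing Fourier analysis on that discrete group. Averaging over suitable vectors of prescribed lengths then suppresses the characters that could give an arithmetic colouring.

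OpenAI [12] proved a definitive statement of this kind for the algebraic plane: a rotation-invariant probability measure on the discontinuous characters is Haar measure. That formulation, the averaging over a countable motion group, and the use of multiple ergodic averages over rotations are due to [12]. Section 2 gives a short proof which allows transcendental numbers and avoids the transfinite induction of [12]. No result of [12] is assumed.

For two colours, monochromatic triangles are counted by pair correlations. For more colours they are not, and further ideas are needed. We pass to a pairwise independent random colouring whose marginals vary measurably (§3). After a harmless modification, the marginals are locally constant on a dense open set (§§4–5). A monodromy argument shows that the probability of a monochromatic side depends only on its length (§6). A second moment argument rules this out (§7).

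**Notation.** Identify $\mathbb R^2$ with $\mathbb C$. Let $\mathbb T$ be the unit circle and $G=\{z\mapsto uz+t:u\in\mathbb T,\ t\in\mathbb C\}$, with its two-sided Haar measure. Let $E\subset\mathbb C$ be a countable algebraically closed field that is closed under conjugation. Every countable subset of $\mathbb C$ lies in such a field. Put
$$K=E\cap\mathbb T,\qquad \Gamma=\{z\mapsto uz+t:u\in K,\ t\in E\}.$$
The group $K$ is divisible. The group $\Gamma$ is countable, solvable (hence amenable) and dense in $G$.

## 2. Spectral rigidity

Let $D$ be the compact dual of the discrete group $(E,+)$. Let $D_c\subset D$ be the $\sigma$-compact subgroup of restrictions of continuous characters of $\mathbb C$. The group $K$ acts on $D$ by $(u\chi)(z)=\chi(uz)$. Write $e_z(\chi)=\chi(z)$ and $(V_uF)(\chi)=F(u\chi)$, so that $V_ue_z=e_{uz}$.

A probability measure $\nu$ on $D$ is *wild* if it is $K$-invariant and $\nu(D_c)=0$. We then also call its transform $\varphi(z)=\int e_z\,d\nu$ wild. This transform is real and depends only on $|z|$.

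**Theorem 3.** *If $\varphi$ is wild, then $\varphi(z)=0$ for all $z\in E\setminus\{0\}$.*

Fix an invariant mean $\mathrm M$ on $K$. We use two standard facts.

First, if $\gamma(u)=\int\lambda(u)\,d\tau(\lambda)$ for a finite complex measure $\tau$ on $\widehat K$, then $\mathrm M\gamma=\tau(\{1\})$ by the mean ergodic theorem. This applies to every matrix coefficient of a unitary representation of $K$. Since $\widehat K$ is torsion-free,
$$\mathrm M_u\gamma(u^k)=\mathrm M_u\gamma(u)\qquad(k\ge1).\tag{1}$$

Second, for a bounded family $(\xi_u)$ in a Hilbert space and a unit vector $\eta$, we have van der Corput's inequality
$$|\mathrm M_u\langle \xi_u,\eta\rangle|^2\le \mathrm M_h\mathrm M_u\langle \xi_{uh},\xi_u\rangle.\tag{2}$$
Indeed, give bounded families the semi-inner product $\mathrm M_u\langle\xi_u,\xi'_u\rangle$ and complete. The right side of (2) is the squared norm of the projection of $(\xi_u)$ onto the shift-invariant vectors. The constant family $\eta$ is such a vector.

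**Lemma 4.** *A wild $\varphi$ is not bounded below by a positive constant on the points of $E$ in any open disc.*

*Proof.* Suppose $\varphi\ge\delta>0$ near $z_0\in E$. Let $C_\varepsilon$ be the closed convex hull of $\{e_z:|z|<\varepsilon\}$ in $L^2(\nu)$, and let $\eta_\varepsilon$ be its element of least norm. Then
$$\|\xi-\eta_\varepsilon\|^2\le\|\xi\|^2-\|\eta_\varepsilon\|^2\qquad(\xi\in C_\varepsilon).$$
As $\varepsilon\downarrow0$, the norms $\|\eta_\varepsilon\|\le 1$ increase, so $\eta_\varepsilon$ converges to some $\eta$. We have $\operatorname{Re}\int e_{z_0}\eta\,d\nu\ge\delta$, so $\eta\ne0$.

For $|z|<\varepsilon$, the vector $e_z\eta_\varepsilon$ lies in $C_{2\varepsilon}$ and has norm $\|\eta_\varepsilon\|$. The same inequality therefore gives $\|e_z\eta-\eta\|\to0$ as $z\to0$. Thus the transform of $|\eta|^2\nu$ extends to a continuous positive definite function on $\mathbb C$. By Bochner's theorem and uniqueness of Fourier transforms, $|\eta|^2\nu$ is carried by $D_c$. Hence $\eta=0$, a contradiction. ∎

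Define $S\varphi(z)=\mathrm M_h\,\varphi((h-1)z)$.

**Lemma 5.** *If $\varphi$ is wild, so is $S\varphi$.*

*Proof.* A wild measure vanishes on every coset of $D_c$. Indeed, if $\chi\notin D_c$ and $u\ne u'$, then $z\mapsto\chi((u-u')z)$ is not in $D_c$. So the cosets $(u\chi)D_c$, $u\in K$, are distinct, and they have equal measure.

Let $\nu=\int\nu_t\,dt$ be the ergodic decomposition. Almost every $\nu_t$ is wild. The mean ergodic theorem gives $S\varphi(z)=\int\widehat{\nu_t}(z)^2\,dt$. This is the transform of $\int\nu_t*\nu_t\,dt$, which is wild by the first paragraph. ∎

**Lemma 6.** *Let $\varphi$ be wild, let $k\ge1$, and let $F\in E[u]$ have degree at most $k$, with coefficient $c$ at $u^k$. Then $|\mathrm M_u\varphi(F(u))|^{2^k}\le S^k\varphi(c)$.*

*Proof.* Put $F_h(u)=(F(uh)-F(u))/u$. Apply (2) with $\xi_u=e_{F(u)}$ and $\eta=1$. Since $\varphi$ is radial,
$$|\mathrm M_u\varphi(F(u))|^2\le \mathrm M_h\mathrm M_u\varphi(F_h(u)).$$
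The polynomial $F_h$ has degree at most $k-1$ and coefficient $c(h^k-1)$ at $u^{k-1}$. This proves the case $k=1$. For $k>1$, Jensen's inequality and induction give the bound $\mathrm M_hS^{k-1}\varphi(c(h^k-1))$. It equals $S^k\varphi(c)$ by Lemma 5 and (1). ∎

**Lemma 7.** *If $\nu$ is wild and ergodic, then $\mathrm M_u\varphi(1+u+wu^k)\to\varphi(1)^3$ as $k\to\infty$, uniformly in $w\in K$.*

*Proof.* Write $e_1=\varphi(1)+f$, where $\int f\,d\nu=0$, and substitute in the last factor of
$$\varphi(1+u+wu^k)=\int e_1\cdot V_ue_1\cdot V_{wu^k}e_1\,d\nu .$$
The constant term contributes $\varphi(1)^3$ to the mean. For the other term apply (2) with $\xi_u=V_ue_1\cdot V_{wu^k}f$. For $k\ge2$, invariance, ergodicity and (1) give
$$\mathrm M_u\langle\xi_{uh},\xi_u\rangle=\mathrm M_u\int (\bar e_1V_he_1)\,V_{wu^{k-1}}(\bar fV_{h^k}f)\,d\nu=\langle V_he_1,e_1\rangle\langle V_{h^k}f,f\rangle.$$
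Let $\tau,\tau'$ be the spectral measures of $e_1,f$ on $\widehat K$. The mean over $h$ of the last expression is
$$(\tau\times\tau')\{(\lambda,\lambda'):\lambda\lambda'^k=1\}.$$
We have $\tau'(\{1\})=0$. Away from $\lambda'=1$, these sets are disjoint for different $k$, because $\widehat K$ is torsion-free. So their measures tend to zero. ∎

*Proof of Theorem 3.* Suppose the theorem fails. By ergodic decomposition and dilation, we may assume that $\nu$ is ergodic and $\varphi(1)\neq0$. By Lemma 7, there are $k\ge2$ and $\delta>0$ with $|\mathrm M_u\varphi(1+u+wu^k)|\ge\delta$ for all $w\in K$.

For every real $r\in E$ close enough to $1$, the circles $|\rho|=r$ and $|1+\rho|=r^k$ meet at some $\rho\in E$. Put $w=-(1+\rho)/\rho^k\in K$. Then $1+u+wu^k=(u-\rho)F_1(u)$ with $F_1\in E[u]$.

The polynomial $F(u)=(1-\bar\rho u)F_1(u)$ has the same modulus as $1+u+wu^k$ on $K$. Its leading coefficient has modulus $r$. By Lemma 6, $S^k\varphi(r)\ge\delta^{2^k}$. Thus the wild function $S^k\varphi$ has a positive lower bound on an annulus, contrary to Lemma 4. ∎

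*Proof of Theorem 2.* Suppose a finite colouring avoids distances $d_n\to\infty$, and take $E$ containing them all. By amenability there is a $\Gamma$-invariant random finite colouring of $E$ avoiding them. Some colour appears at $0$ with probability $\alpha>0$.

Let $\nu$ be the spectral measure, for translations, of the indicator of this event. It is $K$-invariant, $\nu(\{1\})\ge\alpha^2$, and $\widehat\nu(d_n)=0$. Identify $D_c$ with $\mathbb R^2$. Since $K$ is dense in $\mathbb T$, the restriction of $\nu$ to $D_c$ is rotation-invariant. By Theorem 3,
$$0=\widehat\nu(d_n)=\int_{D_c}J_0(d_n|\xi|)\,d\nu(\xi)\longrightarrow\nu(\{1\})>0,$$
where $J_0$ is the Bessel function. This is a contradiction. ∎

## 3. A measurable field of marginals

Fix $T$ as in Theorem 1, with side lengths $a,b,c$, and take $E\supset T$. From now on:

- A *triangle* is a congruent copy of $T$.
- An *edge* is a pair of points at distance $a$, $b$ or $c$.
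- An *apex* of an edge is a point completing it to a triangle.
- A colouring is *good* if every triangle receives exactly two colours.

We assume that a good colouring of $\mathbb C$ exists and seek a contradiction. Let $\mathcal M$ be the compact metrisable space of probability measures on $[0,1]$.

**Proposition 8.** *There is a Borel map $\mu:\mathbb C\to\mathcal M$ with the following property. For almost every $g\in G$ there is a random good colouring $(X_s)_{s\in E}$ in which the $X_s$ are pairwise independent and $X_s$ has law $\mu_{gs}$.*

*Proof.* The partitions of $E$ induced by good colourings form a nonempty compact $\Gamma$-space, so there is an invariant random good partition. Label its classes by independent uniform elements of $[0,1]$. This gives an invariant random good colouring $(X_s)\in[0,1]^E$. Let $\pi$ be the associated representation of $\Gamma$ on $L^2$.

Consider the $\xi\in L^2$ such that $\|\pi(g)\xi-\xi\|\to0$ as $g\in\Gamma$ tends to the identity in $G$. They form a closed invariant subspace containing the constants and stable under conjugation and absolute values. This subspace is therefore $L^2(\mathcal C)$ for an invariant $\sigma$-algebra $\mathcal C$.

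For a bounded real Borel function $\phi$, put
$$n_y=\phi(X_y)-\mathbb E(\phi(X_y)\mid\mathcal C).$$
The vector $n_0$ is fixed by $K$. Its spectral projection onto $D_c$ is fixed by $K$ and continuous under translations, so it lies in $L^2(\mathcal C)$. As $n_0\perp L^2(\mathcal C)$, this projection vanishes. By Theorem 3, the vectors $n_y$, $y\in E$, are pairwise orthogonal.

Let $x\ne y$, and let $r_u$ be rotation about $x$ by $u\in K$. For bounded $\psi$ and bounded $\mathcal C$-measurable $W$, set
$$F(u)=\mathbb E[W\psi(X_x)\,n_{r_uy}]=\mathbb E[(\pi(r_u)^{-1}W)\,\psi(X_x)\,n_y].$$
The first expression is square-summable over $K$ by Bessel's inequality. The second is continuous in $u$. Since $K$ has no isolated points, $F(1)=0$. Hence $X_x$ and $X_y$ are conditionally independent given $\mathcal C$.

Let $\mu_s$ be the conditional law of $X_s$ given $\mathcal C$. Taking a regular conditional distribution, we see that almost surely $(\mu_s)_{s\in E}$ is the family of marginals of a pairwise independent random good colouring. Such families form an analytic subset of $\mathcal M^E$. Choose a Borel subset $\mathcal B$ of it that contains $(\mu_s)$ almost surely.

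The process $s\mapsto\mu_s$ is uniformly continuous in probability. It therefore extends to $\mathbb C$, and the extension has a jointly measurable version. By density of $\Gamma$, the law of $(\mu_{gs})_{s\in E}$ is the same for every $g\in G$. By Fubini's theorem, some realisation satisfies $(\mu_{gs})_{s\in E}\in\mathcal B$ for almost every $g$. ∎

Let $P_x$ be the atomic part of $\mu_x$. This is a Borel map into the standard Borel space of finite measures on $[0,1]$. On purely atomic signed measures use the inner product
$$\langle Q,R\rangle=\sum_jQ(j)R(j),$$
with norm $|\cdot|$. For independent colours whose laws have atomic parts $Q,R$, this is the probability that they agree.

Call a triple $(Q_1,Q_2,Q_3)$ *admissible* if it lies on an affine line and
$$\langle Q_1,Q_2\rangle+\langle Q_2,Q_3\rangle+\langle Q_3,Q_1\rangle=1.\tag{3}$$

**The values of $P$ on almost every triangle are admissible.** Equation (3) holds because exactly one side is monochromatic. For collinearity, let $\phi,\psi$ be bounded Borel functions. The determinant with rows $(1,\phi(X_s),\psi(X_s))$, where $s$ runs over a triangle, vanishes because two rows agree. By pairwise independence, the determinant of the expectations also vanishes. So the three marginals are collinear, and hence so are their atomic parts.

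Here "almost every" refers to Haar measure on $G$, for both mirror images of $T$. The next three sections prove the following.

**Proposition 9.** *There are a dense open set $U\subset\mathbb C$ and constants $\kappa_a,\kappa_b,\kappa_c$ such that $\langle P_x,P_y\rangle=\kappa_{|x-y|}$ for almost every edge $xy$ with $x,y\in U$.*

## 4. Rotating about two points

Fix distinct $v,w\in\mathbb C$. Give $g\in G$ the coordinates $\theta$, its rotation angle, and $\zeta=(gv-v)/(w-v)$. Then $\zeta(gg')=\zeta(g)+e^{i\theta(g)}\zeta(g')$. For small $\delta>0$ put
$$N_\delta=\{g:\ |\theta|<\delta,\ |\operatorname{Im}\zeta|<\delta,\ |\operatorname{Re}\zeta|<\delta^2\}.$$
The measure of $N_\delta$ is a constant times $\delta^4$. Both $N_\delta^{-1}$ and $N_\delta N_\delta$ lie in $N_{O(\delta)}$, as do rotations about $v$ or $w$ through angles $O(\delta)$. The next lemma is an elementary case of the ball–box theorem of sub-Riemannian geometry.

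**Lemma 10.** *Every element of $N_\delta$ is a product $h_1\cdots h_5$ of rotations about $v,w,v,w,v$, in this order, through angles $O(\delta)$.*

*Proof.* If $\alpha_j$ is the rotation angle of $h_1\cdots h_j$, the product has coordinates
$$\theta=\alpha_5,\qquad \zeta=e^{i\alpha_1}-e^{i\alpha_2}+e^{i\alpha_3}-e^{i\alpha_4}.$$
Take $\alpha_2=-\alpha_4=2\delta$. The number $2\cos2\delta+\zeta$ has argument $O(\delta)$ and modulus between $2-O(\delta^2)$ and $2$. So it equals $e^{i\alpha_1}+e^{i\alpha_3}$ for some $\alpha_1,\alpha_3=O(\delta)$. ∎

**Lemma 11.** *Let $0,v,w$ be non-collinear, let $A\subset\mathbb C$ be measurable, and let $\phi,\psi$ be Borel maps from $\mathbb C$ to a standard Borel space. Suppose $\phi(x+uv)=\psi(x+uw)$ for almost every $(x,u)\in A\times\mathbb T$. Then, for almost every $x\in A$, the map $u\mapsto\phi(x+uv)$ is almost everywhere constant.*

*Proof.* Using a countable separating family, we may assume the values are $0$ and $1$. Put $\Phi(g)=\phi(gv)$ and $\Psi(g)=\psi(gw)$. These are invariant under right multiplication by rotations about $v$ and $w$, respectively. They agree almost everywhere on $\{g:g0\in A\}$.

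Let $x$ be a density point of $A$. For $k$ near the identity, $k0=v+(w-v)\zeta-e^{i\theta}v$. With $\operatorname{Re}\zeta$ fixed, this is a local diffeomorphism in $(\operatorname{Im}\zeta,\theta)$, by non-collinearity. Hence, for each fixed $C$,
$$|\{k\in N_{C\delta}:gk0\notin A\}|=o(\delta^4)\tag{4}$$
as $\delta\to0$, uniformly over $g$ with $g0=x$.

Fix such a $g$ and $k\in N_\delta^{-1}N_\delta$, and write $k=h_1\cdots h_5$ by Lemma 10. Passing alternately between $\Phi$ and $\Psi$ gives $\Phi(g_1)=\Phi(g_1k)$ for almost every $g_1$ such that all the points $g_1h_1\cdots h_j0$ lie in $A$. By (4) and right invariance of Haar measure, the exceptional $g_1\in gN_\delta$ have measure $o(\delta^4)$, uniformly in $k$. Integrating over $k$, the pairs in $(gN_\delta)^2$ on which $\Phi$ differs have measure $o(\delta^8)$.

Thus the average $\Phi_\delta(g)$ of $\Phi$ over $gN_\delta$ satisfies $\Phi_\delta(1-\Phi_\delta)=o(1)$, uniformly on the fibre $\{g:g0=x\}$. The fibre is connected and $\Phi_\delta$ is continuous. So the oscillation of $\Phi_\delta$ on the fibre tends to zero. Finally, $\Phi_\delta\to\Phi$ in $L^1_{\rm loc}(G)$, hence almost everywhere along a subsequence. The lemma follows. ∎

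For a dense open $U\subset\mathbb C$ and a finite $S\subset\mathbb C$, let $G_S$ be the set of $g\in G$ mapping at most one point of $S$ outside $U$. It is open and dense.

**Lemma 12.** *If $O\subset G$ is open and connected, so is $O\cap G_S$.*

*Proof.* Intersecting successively over the pairs in $S$, we may assume $S=\{v,w\}$. It suffices to show that each point of $O$ has a neighbourhood meeting only one component of $O\cap G_S$.

Take $g,gk\in G_S$ in a sufficiently small neighbourhood of that point, and write $k=h_1\cdots h_5$ by Lemma 10. Perturb $g$, without changing the components of $g$ and $gk$, so that $gh_1\cdots h_j$ maps both $v$ and $w$ into $U$ for $0\le j\le5$. Performing the five rotations continuously gives a path in $O$ from $g$ to $gk$. During each rotation the pivot stays at a point of $U$, so the path lies in $G_S$. ∎

## 5. Local constancy

**Proposition 13.** *We can modify $P$, preserving admissibility on almost every triangle and the inner product on almost every edge, so that it is locally constant on a dense open set.*

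*Proof.* A *random link pair* at $x$ is $(p,q)=(x+uv,x+uw)$. Here $u\in\mathbb T$ is uniform, and $(v,w)$ is uniform among the finitely many pairs with $v>0$ for which $\{0,v,w\}$ is a triangle. The *circles of $x$* are those centred at $x$ with radii $a,b,c$.

Call $x$ *idle* if $P$ has a single value $L(x)$ almost everywhere on these circles. Let $I$ be the set of idle points. Let $\mathcal V$ be the countable set of values that $P$ takes on sets of positive area. Throughout, we discard null sets of points and triangles.

**Step 1: three observations.**

(a) *For fixed $r>0$ and almost every $x$, any value taken on a positive-length part of the circle of radius $r$ about $x$ lies in $\mathcal V$.* Indeed, the pairs $(y,y')\in\mathbb C^2$ with $P_y=P_{y'}\notin\mathcal V$ form a null set. The map $(x,u,u')\mapsto(x+ru,x+ru')$ pulls null sets back to null sets.

In particular, for almost every pair at distance $r$ with equal values, the common value lies in $\mathcal V$.

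(b) *Almost every $x$ at which $P_p=P_q$ almost surely is idle.* This follows from Lemma 11.

(c) *Let $B,B'$ be disjoint Borel sets. For almost every $x$ at which "$p\in B\iff q\in B'$" holds almost surely, we have $p\notin B$ almost surely.* By Lemma 11, each circle of $x$ lies essentially inside or essentially outside $B$. Suppose, say, that the $a$-circle lies in $B$. Then the $b$- and $c$-circles lie in $B'$. Link pairs between these two circles put the $b$-circle in $B$, a contradiction.

**Step 2: normalising the idle points.** For $Q\ne0$ put
$$Q^*=\frac{1-|Q|^2}{2|Q|^2}\,Q.$$
Then $(Q^*,Q,Q)$ is admissible, and $Q^*=Q$ exactly when $|Q|^2=1/3$. Replace $P_x$ by $L(x)^*$ at every idle $x$. Note that $L(x)\ne0$ by (3).

A triangle with two idle vertices had three equal values of squared norm $1/3$, so it is unchanged. A triangle with exactly one idle vertex stays admissible and keeps its three inner products.

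After this change, $P_x=L(x)^*$ also holds with $I$ and $L$ defined from the new field. This is clear if almost no point on the circles of $x$ was changed. Otherwise $x$ lies in a positive measure of triangles $(x,p,q)$ with new values $(Q,Q^*,Q)$, and idleness forces $L(x)=Q=Q^*$. From now on $I,L,\mathcal V$ refer to the new field, to which Step 1 also applies.

**Step 3: completing a pair.** Let $\operatorname{Sol}(Q,R)$ be the set of vectors completing $(Q,R)$ to an admissible triple. When it is nonempty, there are three cases.

- If $Q=R$, it is an affine hyperplane with normal $Q$.
- If $|Q|\ne|R|$, it is a single point, since the left side of (3) has slope $|R|^2-|Q|^2$ along the line $Q+s(R-Q)$. We call such a pair *rigid*.
- If $Q\ne R$ and $|Q|=|R|$, it is the whole line through $Q$ and $R$.

In the last case, let $M$ be the point of the line nearest to $0$. Then $Q$ and $R$ are the two points of the line at distance $t>0$ from $M$, where $3|M|^2-t^2=1$. So the line determines $\{Q,R\}$, and $|Q|^2>1/3$. The line meets each of $\operatorname{Sol}(Q,Q)$ and $\operatorname{Sol}(R,R)$ in exactly one point, because $\langle Q,Q-R\rangle=\langle R,R-Q\rangle\ne0$.

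Say that two link pairs at $x$ *determine* $P_x$ if the solution sets of their values intersect in exactly $\{P_x\}$.

**Step 4: for almost every $x\notin I$, with positive probability two independent link pairs avoid $I$ and determine $P_x$.**

Suppose this fails at $x\notin I$, and put $Q_0=P_x$. By Step 3, the link pairs that avoid $I$ and have unequal values, if any occur, almost surely have one fixed set of values $\{Q,R\}$, with $|Q|=|R|$. Call these *type 1*. If type 1 occurs, then $Q,R\in\mathcal V$ by (a), and pairs avoiding $I$ almost never have values $(Q,Q)$ or $(R,R)$.

A link pair with $p\in I$ has values $(Q_0^*,Q_0)$. If $Q_0^*\ne Q_0$, then $q\notin I$, and we call the pair, in either order, *type 2*. Every pair with unequal values has type 1 or type 2.

*Suppose type 2 occurs.* Then $Q_0\in\mathcal V$, and no pair has values $(Q_0,Q_0)$, since $|Q_0|^2\ne1/3$. Put $B=\{P=Q_0\}\setminus I$. If type 1 occurs with $Q_0\in\{Q,R\}$, say $Q_0=Q$, put $B'=I\cup\{P=R\}$. Otherwise put $B'=I$.

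*Suppose only type 1 occurs.* Any pair meeting $I$ has values $(Q_0,Q_0)$ with $|Q_0|^2=1/3$, so it involves neither $Q$ nor $R$. Put $B=\{P=Q\}$ and $B'=\{P=R\}$.

In both cases $B$ and $B'$ are disjoint, $p\in B\iff q\in B'$ almost surely, and $p\in B$ with positive probability. There are only countably many choices of $(B,B')$, so by (c) these $x$ form a null set. If neither type occurs, (b) applies. This proves Step 4.

**Step 5: $P_x\in\mathcal V$ for almost every $x\notin I$.**

In almost every triangle, a vertex opposite a rigid pair has its value in $\mathcal V$. Indeed, it has the same value as its mirror image in the opposite side, so (a) applies.

Suppose $P_x\notin\mathcal V$. A link pair $(p,q)$ is then not rigid, and $P_x\ne P_p,P_q$ by (a). If $P_p=P_q$, this value is in $\mathcal V$. Otherwise $|P_p|=|P_q|\ne|P_x|$, since a line meets a sphere in at most two points. The other two sides of the triangle are then rigid, so again $P_p,P_q\in\mathcal V$.

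By Step 4, if also $x\notin I$, then $P_x$ is determined by four elements of $\mathcal V$. So it lies in a fixed countable set. Each value outside $\mathcal V$ is taken on a null set, which proves Step 5.

**Step 6: determining twice.** Starting at any $x\in\mathbb C$, choose two independent link pairs. At each of the four resulting points, independently choose two more. This gives sixteen leaves $x+\xi_i$. Each $\xi_i$ is a sum of two independent vectors uniform on circles, so its law is absolutely continuous.

Let $f_Q(x)$ be the probability that all leaf values lie in $\mathcal V$ and that two rounds of intersecting solution sets give single points, with final output $Q$. This event depends only on a countably valued measurable function evaluated at the leaves. Continuity of translation in $L^1_{\rm loc}$, applied to each leaf separately, shows that $f_Q$ is continuous.

For almost every $x$, the only possible output is $P_x$. So $P=Q$ almost everywhere on the open set $U_Q=\{f_Q>0\}$. By Step 4 applied at both levels, and Step 5, the sets $U_Q$ cover almost every non-idle point.

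Let $U'$ be the complement of the closure of $\bigcup_Q U_Q$. Almost every point of $U'$ is idle. For almost every pair $x,x'\in U'$ with $|x-x'|<2a$, the two $a$-circles meet at a point $y$ with $L(x)=P_y=L(x')$. To see this, parametrise such pairs as $(y+au,y+au')$. Hence $P=L^*$ is locally almost everywhere constant on $U'$.

The set $U=U'\cup\bigcup_QU_Q$ is open and dense. After a change on a null set, $P$ is locally constant on $U$. ∎

## 6. Proof of Proposition 9

Take $P$ and $U$ from Proposition 13. By local constancy, (3) holds on every triangle in $U$. For an edge $vw$, put
$$m_{vw}(g)=\langle P_{gv},P_{gw}\rangle\qquad(gv,gw\in U).$$
Say that $vw$ *splits* on an open set $O\subset G$ if $m_{vw}=h_v+h_w$ wherever it is defined in $O$, where each $h_s$ is a locally constant function on $\{g\in O:gs\in U\}$.

On a connected $O$, a splitting is unique up to adding a constant to $h_v$ and subtracting it from $h_w$. Indeed, for two splittings, $h_v-h_v'$ and $h_w'-h_w$ glue to a locally constant function on $O\cap G_{\{v,w\}}$. That set is connected by Lemma 12.

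**Step 1: if one side of a triangle $vws$ splits on $O$, so do the others.** Suppose $vw$ splits. On a component $O'$ of $\{g\in O:gs\in U\}$, define
$$h_s=m_{vs}+h_v\quad\text{where }gv\in U,\qquad h_s=1-m_{ws}-h_w\quad\text{where }gw\in U.$$
By (3), these definitions agree on the overlap. They give a locally constant function on $O'\cap G_{\{v,w\}}$, which is constant by Lemma 12. Extend it to $O'$. Then $m_{vs}=h_s-h_v$ and $m_{ws}=1-h_w-h_s$ are splittings.

**Step 2: each side of $T$ splits near every $g\in G$.** Let $\Gamma_0$ be generated by the reflections in the side lines of $T$ and the half-turns about its side midpoints. Every triangle $\gamma T$, $\gamma\in\Gamma_0$, is joined to $T$ by a finite chain of triangles in which consecutive ones share a side.

Let $\Lambda$ be the translation subgroup of $\Gamma_0$. It contains the side vectors of $T$. It is invariant under rotation through twice each angle of $T$.

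Suppose $\Lambda$ is dense. Then some vertex $s$ of some $\gamma T$ has $gs\in U$. The value $P_{g's}$ is constant for $g'$ near $g$, so the sides at $s$ split near $g$. Step 1 carries this back to $T$.

Suppose $\Lambda$ is not dense. The identity component of its closure is a proper linear subspace invariant under rotation through twice an acute angle, so it is zero. Thus $\Lambda$ is a lattice. By the crystallographic restriction, all angles of $T$ are multiples of $30^\circ$ or $45^\circ$. Since $T$ is not equilateral, it is right-angled or has angles $30^\circ,30^\circ,120^\circ$.

In these cases, every edge $vw$ has a closed walk $w=w_0,\dots,w_n=w$ of odd length such that each $vw_iw_{i+1}$ is a triangle. Indeed, three steps can rotate $w$ about $v$ through any signed sum of the three angles. For a right triangle one such sum is $0$. In the other case use the sum $120^\circ$ three times. Taking the alternating sum of (3) gives
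$$2m_{vw}=\sum_{i=0}^{n-1}(-1)^i(1-m_{w_iw_{i+1}}).$$
The right side does not involve $v$. There is a similar formula not involving $w$. Let $S$ contain the points of both formulas. Together they extend $m_{vw}$ to a locally constant function on $G_S$. By Lemma 12, $m_{vw}$ is constant, and so it splits.

**Step 3: each side $vw$ of $T$ splits on $G$.** By Step 2 and uniqueness, the germs of splittings form a covering space of $G$. The group $\pi_1(G)\cong\mathbb Z$ is generated by a loop of rotations that keeps $gv$ at a fixed point of $U$. Along a lift of this loop the value of $h_v$ is constant, and that value determines the germ. So the monodromy is trivial, and a global splitting exists.

**Step 4: conclusion.** The fibres of $g\mapsto gv$ are connected, so $h_v$ is a locally constant function of $gv\in U$. The same holds for $h_w$. Symmetrising, for each $r\in\{a,b,c\}$ we get a locally constant $H_r:U\to\mathbb R$ with
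$$\langle P_x,P_y\rangle=H_r(x)+H_r(y)\qquad(x,y\in U,\ |x-y|=r).$$
For a triangle $xyz$ in $U$ with opposite sides $a,b,c$, equation (3) becomes
$$(H_b+H_c)(x)+(H_a+H_c)(y)+(H_a+H_b)(z)=1.$$
So $H_b+H_c$ takes the same value at $x$ and at its mirror image in $yz$, when all four points lie in $U$.

The distance between these mirror images is a fixed positive number. Any two points of $U$ are joined by a finite chain of such mirror pairs. An arbitrarily small translation puts the chain and its auxiliary points in $U$. Hence $H_b+H_c$ is constant. The same holds for the other two sums, so each $H_r$ is constant.

The modification in Proposition 13 preserved inner products on almost every edge. This proves Proposition 9 for the original field. ∎

## 7. Pairwise independent colourings

For a random colouring, we continue to write $P_s$ for the atomic part of the law of $X_s$.

**Lemma 14.** *Consider a pairwise independent random good colouring of an edge $xz$ and four distinct apexes $y_1,\dots,y_4$. Suppose that $P_x=P_{y_1}=\dots=P_{y_4}=Q$, that $P_z=R$, and that $|Q|^2=\langle Q,R\rangle=1/3$. Then $Q=R$ is uniform on three colours. Identifying these colours with the cube roots of unity, we have almost surely*
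$$X_{y_1}+\dots+X_{y_4}=-2\,\overline{X_xX_z}.\tag{5}$$

*Proof.* By pairwise independence, a colour that is not an atom of its own law almost surely differs from all the others. If $Q$ had mass less than $1$, this would happen at both $x$ and $y_1$ with positive probability, giving a rainbow triangle. So $Q$ has mass $1$.

Fix a colour $j$ with $p=Q(j)>0$, and put $r=R(j)$. Let $N_j$ count the apexes of colour $j$. Then
$$\mathbb EN_j=4p,\qquad \mathbb EN_j^2=4p+12p^2.$$
Let $A_j$ be the event that exactly one of $X_x,X_z$ equals $j$, or that $X_x=X_z\ne j$. We have $N_j=0$ outside $A_j$. By Cauchy–Schwarz,
$$\frac13+p+r-3pr=\Pr(A_j)\ge\frac{4p}{1+3p}.\tag{6}$$
If $p>1/3$, this rearranges to
$$r\le\frac{3p-1}{3(3p+1)}\le\frac16<\frac p2.\tag{7}$$

Suppose some $j$ has $Q(j)>1/3$. For $l\ne j$, the event $X_x=j$, $X_{y_1}=l$ forces $X_z\in\{j,l\}$. Hence
$$Q(j)Q(l)\le R(j)Q(l)+Q(j)R(l).$$
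With (7), this gives $R(l)\ge Q(l)/2$. Applying (7) to $l$ then shows that $Q(l)\le1/3$. So in
$$\sum_l\Bigl(R(l)-\frac{Q(l)}2\Bigr)\Bigl(Q(l)-\frac13\Bigr)$$
every term is nonpositive, and the term $l=j$ is negative. But the sum equals $\frac13\bigl(1-\sum_lR(l)\bigr)\ge0$, a contradiction.

Thus $Q(j)\le1/3$ for all $j$. Since $|Q|^2=1/3$, the measure $Q$ is uniform on three colours. For each of them equality holds in (6), so $N_j=2\cdot\mathbf 1_{A_j}$. Then
$$\tfrac43=\mathbb E(N_j\mid X_x=j)=2(1-R(j)),$$
so $R=Q$.

Finally, if $X_x\ne X_z$, each of these two colours appears on two apexes. If $X_x=X_z$, each of the other two colours does. Both cases give (5). ∎

**Proposition 15.** *There is a finite set $S\subset E$ with no pairwise independent random good colouring in which, for edges $xy$, the probability $\Pr(X_x=X_y)$ depends only on $|x-y|$.*

*Proof.* For each side of $T$, join its endpoints by a path in $E$ whose steps have length twice the altitude on that side. For each step, add two points that make its endpoints mirror-image apexes of a copy of that side. Then add all apexes of all edges present, and do this three times in total. Let $S$ be the resulting set.

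Suppose such a colouring exists, with probabilities $\kappa_a,\kappa_b,\kappa_c$. As in §3, the values of $P$ on each triangle are admissible.

*First, $\kappa_a=\kappa_b=\kappa_c=1/3$.* Otherwise, relabel so that $\kappa_c\ne\kappa_b$. In a triangle $xyz$ with opposite sides $a,b,c$ we have
$$\langle P_x,P_y-P_z\rangle=\kappa_c-\kappa_b\ne0.$$
So $P_y\ne P_z$, and this equation together with collinearity determines $P_x$ from $P_y,P_z$. Hence mirror-image apexes of such a side have equal values. Following the chosen path, the endpoints of the side $a$ of $T$ have equal values, a contradiction.

*Next, $P_x=P_z$ whenever the edge $xz$ has four apexes, all in $S$.* Suppose not. Write the line through $P_x,P_z$ as $M+tW$, with $M\perp W$ and $|W|=1$. For each apex $y$, the parameters satisfy $t_xt_y=t_yt_z=t_xt_z$. As $t_x\ne t_z$, we get $t_y=0$ and $t_xt_z=0$. Interchanging $x$ and $z$ if necessary, $t_x=0$. Lemma 14 now gives $P_x=P_z$, a contradiction.

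A side has four apexes when the other two sides have different lengths. Since $T$ is not equilateral, at least two sides of every triangle have four apexes. So $P$ is constant on any triangle whose sides have all their apexes in $S$.

Label $T=xyz$ so that $xz$ has four apexes, and let $x'$ be the mirror image of $x$ in the line $yz$. By the choice of $S$, Lemma 14 applies to both $xz$ and $x'z$, with the same three colours. Let $y_k$ and $y_k'$ be their respective apexes. By (5) and pairwise independence,
$$\mathbb E\Bigl[\sum_kX_{y_k}\cdot\overline{\sum_kX_{y_k'}}\Bigr]=4\,\mathbb E\bigl[\overline{X_x}X_{x'}\bigr]=0.$$
Also by pairwise independence, the left side equals the number of common apexes of the two edges. This is at least $1$, since $y$ is one of them. This contradiction proves the proposition. ∎

*Proof of Theorem 1.* Suppose a colouring has no monochromatic and no rainbow copy of $T$. It is then good. Take $\mu$, $U$ and $S$ from Propositions 8, 9 and 15.

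The set of $g\in G$ with $gS\subset U$ is nonempty and open. For almost every such $g$, Proposition 8 gives a pairwise independent random good colouring of $S$. By Proposition 9 it satisfies
$$\Pr(X_x=X_y)=\langle P_{gx},P_{gy}\rangle=\kappa_{|x-y|}$$
on every edge of $S$. This contradicts Proposition 15. ∎

## References

1. B. Bukh, *Measurable sets with excluded distances*, Geom. Funct. Anal. 18 (2008), 668–697.
2. X. Cheng and Z. Xu, *Euclidean Gallai–Ramsey for various configurations*, Discrete Comput. Geom. 73 (2025), 1037–1052.
3. G. Currier, K. Moore and C. H. Yip, *Any two-coloring of the plane contains monochromatic 3-term arithmetic progressions*, Combinatorica 44 (2024), 1367–1380.
4. J. Davies, *Odd distances in colourings of the plane*, Geom. Funct. Anal. 34 (2024).
5. J. Davies, *Measurable obstructions for unmeasurable colourings*, arXiv:2610.12301.
6. J. Davies, R. McCarty and M. Pilipczuk, *Prime and polynomial distances in colourings of the plane*, arXiv:2308.02483.
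7. P. Erdős, R. L. Graham, P. Montgomery, B. L. Rothschild, J. Spencer and E. G. Straus, *Euclidean Ramsey theorems III*, in Infinite and Finite Sets, North-Holland, 1975, 559–583.
8. Fang, Ge, Shu, Xu, Xu and Yang, *Canonical Ramsey: triangles, rectangles and beyond*, preprint; as cited in [13].
9. H. Furstenberg, Y. Katznelson and B. Weiss, *Ergodic theory and configurations in sets of positive density*, in Mathematics of Ramsey Theory, Springer, 1990, 184–198.
10. P. Gehér, A. Sagdeev and G. Tóth, *Canonical theorems in geometric Ramsey theory*; as cited in [13].
11. Y. Mao, K. Ozeki and Z. Wang, *Euclidean Gallai–Ramsey theory*, preprint, 2022.
12. OpenAI, *The Euclidean plane is not five-colorable*, preprint, 23 September 2026. The rigidity theorem is restated as Theorem 5.1 of arXiv:2610.15424.
13. T. Rauch-Müller and A. Sagdeev, *Monochromatic or rainbow triangles in the triangular lattice*, arXiv:2611.13066.
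14. L. E. Shader, *All right triangles are Ramsey in $E^2$!*, J. Combin. Theory Ser. A 20 (1976), 385–389.
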